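\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\U}{{\rm U}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\diag}{{\rm diag}}
\newcommand{\Cc}{{\mathcal C}}
\newcommand{\Gg}{{\mathcal G}}
\newcommand{\Nn}{{\mathcal N}}
\newcommand{\Oo}{{\mathcal O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\up}{\upsilon}
\newcommand{\step}[1]{\medskip\noindent{\it #1}\ }

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Partially hyperbolic convex energy surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
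\maketitle

\section{Introduction}

A closed characteristic on a hypersurface in $\R^{2n}$ is elliptic if all its
Floquet multipliers lie on the unit circle. When the hypersurface is a level
of a strictly convex Hamiltonian, the linearized flow along each
characteristic is a positive path in $\Sp(2n)$, and Krein's theory restricts
the way in which its eigenvalues can leave the circle. Lalonde and
McDuff~\cite{LM} followed positive paths outside the circle, and found that a
single such path has a good deal of freedom. The corresponding nonlinear
question is whether all the positive paths along a convex energy surface can
be unstable at once. Ekeland~\cite{E1} asked this for closed orbits, and the
assertion that every compact strictly convex hypersurface carries an elliptic
closed characteristic became known as the stability conjecture.

The conjecture holds under a pinching condition~\cite{E2}, for symmetric
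hypersurfaces~\cite{DDE}, and when there are finitely many closed
characteristics~\cite{LZ}. Recently Shibata~\cite{Sh} (for $n=2$) and
Wang~\cite{W} (for all $n\ge2$) found counterexamples of class $C^2$. These are
limits of infinite sequences of perturbations, and they leave open the
possibility that the conjecture is true for generic hypersurfaces, or for
analytic ones. In this paper we show that in suitable high dimensions it fails
on an open set. We construct a smooth strictly convex hypersurface on which
every characteristic, closed or not, is exponentially unstable, in a way that
survives all $C^2$-small perturbations.

\subsection*{Main results}

We identify $\R^{2n}$ with $\C^n$, write $J$ for multiplication by $i$, and
take $J\nabla H$ as the Hamiltonian vector field of $H$. Complex coordinates
are written $q^*+iq$, so that $\dot q=\partial H/\partial q^*$ and
$\dot q^*=-\partial H/\partial q$. A compact connected hypersurface $\Sigma$ is
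{\bf strictly convex} if its principal curvatures are positive. Let $X$ be a
vector field which spans the characteristics of $\Sigma$, and let $\phi^t$ be
its flow. This induces a linear flow $\Phi^t$ on the symplectic bundle
$$
\xi=T\Sigma/\R X\cong(\C X)^\perp ,
$$
which has rank $2\nu$, where $\nu=n-1$. We call $\Sigma$ {\bf partially
hyperbolic} if there is a continuous invariant splitting
$\xi=E^u\oplus E^c\oplus E^s$, with $E^u,E^s\ne0$, such that for some $t>0$
$$
|\Phi^tv^u|>\max(1,|\Phi^tv^c|),\qquad |\Phi^tv^s|<\min(1,|\Phi^tv^c|)
$$
for all unit vectors $v^u,v^c,v^s$ of the three summands at the same point.
This does not depend on the choice of $X$.

By Atiyah--Todd~\cite{AT} and Adams--Walker~\cite{AW}, there is for each $k$ an
explicit integer $M_k$ such that the fibration $\U(n)/\U(n-k)\to S^{2n-1}$ has a
section exactly when $M_k$ divides $n$.

\begin{theorem}\label{thm:main}
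Let $n\ge85$ be a multiple of $M_{29}$. Then $\R^{2n}$ contains a $C^\infty$
strictly convex hypersurface $\Sigma$ which is partially hyperbolic, with
$\dim E^u=\dim E^s=2$. Its principal curvatures lie in $[1/20,3]$.
\end{theorem}

\begin{theorem}\label{thm:cons}
For these $n$, there are $c>0$ and a nonempty $C^2$-open set $\Oo$ of strictly
convex hypersurfaces in $\R^{2n}$ with the following properties.
\begin{description}
\item[(i)] On any hypersurface in $\Oo$, each closed characteristic of length
$P$ has two multipliers of modulus at least $e^{cP}$. In particular, none is
elliptic.
\item[(ii)] $\Oo$ contains a level set of a polynomial whose Hessian is positive
definite on all of $\R^{2n}$.
\item[(iii)] The Reeb flow of any smooth hypersurface in $\Oo$ has positive
entropy with respect to the Liouville measure.
\end{description}
\end{theorem}

Partial hyperbolicity is essentially the only possible source of such an open
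set, because a $C^2$-generic energy level is either partially hyperbolic or
carries elliptic orbits~\cite{BRT}. We do not claim that the closed orbits are
hyperbolic, and we have not tried to make $n$ small.

The proof of Theorem~\ref{thm:main} constructs an invariant field of cones. We
start in \S2 from a convex hypersurface $\Sigma_0$ whose linearized flow is
almost unitary and whose short closed orbits are weakly hyperbolic. Away from
these orbits there are long, thin, disjoint flow boxes. A given Hamiltonian
diffeomorphism can be inserted in a long enough box by a $C^2$-small
perturbation, so that convexity is kept. In \S3 we construct the
diffeomorphisms to be inserted. They have bounded displacement and contract a
field of cones whose position is governed by three oscillating functions, which
we call profiles. As in Nash's work~\cite{Na}, they are made of finitely many
oscillations with widely separated frequencies.

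There are two main difficulties. The first is that the flow has no closed
cross section, so the inserted maps must be cut off, and this destroys the
contraction. We arrange that a cut-off map widens the cones by a controlled
amount, and that each orbit meets a bounded number of cut-off maps between two
complete ones. The second is that there are no long flow boxes near a short
orbit. There the cones must be preserved by the linear flow alone, while still
oscillating. We achieve this in \S4 by taking the profiles to be homogeneous
Weierstrass functions. Their degree is so small that the cost of the inserted
maps grows more slowly than the length of the available boxes.

\section{Basic facts}

In this section $C$ and $c$ denote positive constants which depend only on $n$.
We fix a smooth nondecreasing function $\psi$ which is $0$ on $(-\infty,0]$ and
$1$ on $[1,\infty)$.

\subsection{A cone criterion}

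All our cones are closed and invariant under multiplication by real scalars.

\begin{lemma}\label{le:cone}
Let $\Cc,\Cc'$ be cones in $\R^{2\nu}$ with $\Cc-\{0\}\subset{\rm int}\,\Cc'$.
Assume that $\Cc'$ contains a $2$-plane and meets some subspace of codimension
$2$ only in $0$. Suppose that each orbit on $\Sigma$ can be cut into segments,
and the fibers of $\xi$ at the cuts identified with $\R^{2\nu}$, so that the
linearized flow along each segment takes $\Cc'$ into $\Cc$. If the durations of
the segments and the distortions of the identifications are uniformly bounded,
then $\Sigma$ is partially hyperbolic with $\dim E^u=\dim E^s=2$.
\end{lemma}

\begin{proof}
Let $s_1\ge s_2\ge\cdots$ denote singular values. Bochi and
Gourmelon~\cite{BG} prove two facts. If a compact set of invertible matrices
strictly preserves a cone such as $\Cc'$, then $s_2/s_3$ grows uniformly
exponentially along products of these matrices. If $s_j/s_{j+1}$ grows
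uniformly exponentially for a linear cocycle over a compact space, then the
cocycle has a dominated splitting of index $j$. Since $\Phi^t$ is symplectic,
its singular values occur in reciprocal pairs. We therefore get dominated
splittings of indices $2$ and $2\nu-2$. Also $s_3\ge1$, so that $E^u$ is
expanded and $E^s$ is contracted.
\end{proof}

\subsection{Short closed orbits}

Let $\ga$ be a closed orbit of $H$ on the regular level $\{H=1/2\}$, with
minimal period $P$. Let $S_\theta(t)$, $0\le\theta\le1$, be a smooth
$P$-periodic family of quadratic forms on $\xi_{\ga(t)}$ with $S_0=0$, extended
by zero on $\C X$. Denote by $M_\theta$ the monodromy on $\xi$ of the equation
$\dot v=J(H''+S_\theta)v$.

\begin{lemma}\label{le:pert}
Given $P'$ and $\eta>0$, there are smooth functions $h$ and $\theta$, supported
in the $\eta$-neighbourhood of $\ga$, with the following properties.
\begin{description}
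\item[(i)] $\|h\|_{C^1}<\eta$, and $h''(p)$ is within $\eta$ of some
$S_{\theta(p)}(t)$. The curve $\ga$ is an orbit of $H+h$ with monodromy $M_1$.
\item[(ii)] Let $\ga'\ne\ga$ be a closed orbit on $\{H+h=1/2\}$, of period at
most $P'$, which meets the support of $h$. Then there are $k\ge1$ and
$\theta_*$ such that $M_{\theta_*}^k$ has the eigenvalue $1$. Moreover, up to
errors $\eta$, the period of $\ga'$ is $kP$, its monodromy is
$M_{\theta_*}^k$, and $\theta=\theta_*$ along it.
\end{description}
\end{lemma}

\begin{proof}
Write nearby points as $\ga(t)+u$ with $u\perp\dot\ga(t)$, and put
$$
\theta=\psi(\de\log(1/|u|)-1),\qquad h=\tfrac12S_\theta(t)(u,u).
$$
The derivatives of $\theta$ of order $j=1,2$ are $O(\de|u|^{-j})$, which gives
(i) for small $\de$. The perturbed vector fields are uniformly Lipschitz. Hence
along $\ga'$ the distance $|u|$ changes by a bounded factor, and $\theta$
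changes by $O(\de)$. Now take a sequence of such orbits with $\de\to0$. Along a
subsequence, $\theta$ tends to a constant $\theta_*$, the periods tend to some
$kP$, and the linearized equations tend to the equation for $S_{\theta_*}$. The
curves $u/\max|u|$ then converge to a nonzero $kP$-periodic solution in $\xi$
of this equation. This proves (ii).
\end{proof}

Let $Y$ be the linear Hamiltonian vector field $\dot q_j=\la_jq_j$,
$\dot q_j^*=-\la_jq_j^*$ on $\C^\nu$. The rates satisfy $1\le|\la_j|\le2$ and
will be specified in \S4. The next result comes from finitely many stages of an
induction like those of~\cite{Sh,W}. The additional point is that the
linearized flow stays almost unitary.

\begin{prop}\label{prop:base}
For each small $\ka>0$ there is a smooth hypersurface $\Sigma_0$ with principal
curvatures in $[1/10,5/2]$, a characteristic vector field $X$ with
$1/2\le|X|\le2$, and a compatible Hermitian metric on $\xi$ within a factor $2$
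of the Euclidean one, such that:
\begin{description}
\item[(i)] $\left|\frac d{dt}\log|\Phi^tv|\right|\le C\ka$ for all $v\ne0$.
\item[(ii)] There are finitely many closed orbits of period $P\le1/\ka$. Each
has $P\ge1$ and a neighbourhood
$$
\{(t,w)\in\R\times\C^\nu:|w|<r_0\}\,/\,(t+P,w)\sim(t,\varsigma w)
$$
in which $X=\partial_t+\ka Yw$, and in which the symplectic form and the metric
of $\xi$ are those of $\C^\nu$. Here $\varsigma$ is a diagonal matrix with
entries $\pm1$, the first $28$ of which are equal.
\end{description}
\end{prop}

We call the orbits in (ii) {\bf short}.

\begin{proof}
We only consider orbits of period at most $2/\ka$. We modify $H=|p|^2/2$ in a
number of stages which depends only on $\ka$, and write $o(1)$ for quantities
which can be made arbitrarily small by taking the errors in this and all
earlier stages small. Until the last stage, $H-|p|^2/2$ will be $o(1)$ in $C^1$
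and $H''J-JH''$ will be $o(1)$. So $\Phi^t$ is unitary up to $o(1)$ for
$|t|\le2/\ka$. Call a closed orbit {\it treated} if, in some unitary basis, its
monodromy is a sum of $2\times2$ blocks $\pm\diag(e^a,e^{-a})$ with $a>0$.

\step{Treating one orbit.} Suppose that the monodromy $M$ of $\ga$ does not have
the eigenvalue $1$. We deform it in three steps, avoiding this eigenvalue.

(a) By compactness we may suppose that $M$ is close to a fixed unitary matrix
$U$. After conjugation by a path near the identity, $M$ preserves
$\ker(U-1)$ and its orthogonal complement. On the complement, deform $M$ to
$U$. On the kernel, $M=\exp JS$ with $S$ small and nondegenerate. Deform $S$
through such forms to a diagonal form with entries $\pm a$. Now $M$ is a sum of
hyperbolic blocks and of rotations through angles in $(0,2\pi)$.

(b) Increase to $\pi$ all angles which are at most $\pi$, and then make these
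blocks slightly hyperbolic.

(c) Decrease the other angles to $\pi+a$, with $a$ small. Then, in all these
blocks at once, follow $-\exp(aJ\,\diag(1,b))$ as $b$ goes from $1$ to $-1$.

The resulting path satisfies $M_\theta=M\exp(JR_\theta)\exp E_\theta$, where
$E_\theta=o(1)$ and $R_\theta$ is symmetric, commutes with $J$ and has norm at
most $\pi$. Before step (c) we have $R_\theta\ge0$. Let $s(t)$ increase from $0$
to $1$ on $[0,P]$, with $s'\le1.01/P$ and $s'=0$ near the ends. The path
$\Phi^t\exp(s(t)JR_\theta)\exp(s(t)E_\theta)$ is the fundamental solution
for a form
$$
S_\theta(t)=s'(t)\,\Phi^tR_\theta(\Phi^t)^{-1}+o(1).
$$
By Lemma~\ref{le:pert}, we can therefore treat $\ga$ while changing $H''$ by at
most $1.01\pi/P+o(1)$. The change commutes with $J$ up to $o(1)$, and is
$\ge-o(1)$ at the points whose parameter $\theta$ precedes step (c). All new
closed orbits have period at least $2P-o(1)$.

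\step{The induction.} Start from an irrational ellipsoid close to the unit
sphere, and treat its $n$ closed orbits. Then $0.49\le H''\le1.51$. Before each
later stage, we make all the orbits under consideration nondegenerate by a
$C^\infty$-small perturbation away from the treated ones~\cite{Ro}. They are
then finite in number, and can be treated in disjoint neighbourhoods.

In the second stage we treat the remaining orbits of period at most $5.8\pi$.
They have $k=2$ in Lemma~\ref{le:pert}(ii), so $H''$ changes by less than
$0.26$. If $\theta_*$ precedes step (c), then $H''\ge1-o(1)$ along the orbit
before this change. Otherwise $\theta_*$ is the moment $b=0$ of step (c), since
this is the only moment of that step at which $M_\theta^2$ has the eigenvalue
$1$. The monodromy of the orbit is then $\exp JS$, where $S$ is small and has
at least $\nu$ positive eigenvalues. When we apply step (a) to this orbit, we
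can pair each negative entry with a positive one. Only small positive angles
occur, step (c) is not needed, and the change in $H''$ is $\ge-o(1)$. Thus
$0.48\le H''\le1.78$ after the second stage.

Suppose now that all orbits of period at most $P$ are treated. We treat those
of period at most $1.9P$. This creates no new orbit of period at most $1.9P$,
and changes $H''$ by at most $1.01\pi/P+o(1)$. Starting from $P=5.8\pi$, these
changes add up to less than $0.37$. We end with $0.11\le H''\le2.2$, and with
all orbits of period at most $2/\ka$ treated.

\step{The last stage.} For a treated orbit, at least $28$ of the blocks have the
same sign, and we list these first. Choose a unitary frame along the orbit,
closing up by $\varsigma$, in which the linearized flow has generator $o(1)$.
We can order the axes so that the monodromy is $\varsigma\exp(PY_0)$, where $Y_0$
is small and diagonal and has the same signs as $Y$. Deform the generator to
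$Y_0$ keeping the monodromy fixed, and then linearly to $\ka Y$. By
Lemma~\ref{le:pert} this changes $H''$ by $O(\ka)$. It creates no orbit of
period at most $2/\ka$, because all the monodromies are hyperbolic.

In symplectic tubular coordinates $(t,E,w)$ adapted to this frame, the
hypersurface is now the graph $E=-\ka H_Y(w)+O(|w|^3)$, where $H_Y$ generates
$Y$. Cut off the remainder near the orbit. This is a $C^2$-small change, so it
also creates no such orbit. Finally, rescale $X$ and interpolate the metric in
a small shell $r_0\le|w|\le2r_0$, to make them standard for $|w|<r_0$. The
cut-off function has derivative $O(\ka)$ along $X$, so (i) holds.
\end{proof}

\subsection{Towers and frames}

Let $\Nn(r)$ be the union of the sets $\{|w|<r\}$ around the short orbits.
Choose a smooth family of transversals through the points $p\in\Sigma_0$, each
parametrized by a ball in $\xi_p$ in the obvious way to first order. Near the
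short orbits we use the slices $t={\rm const}$. Let $D(p,\de)$ be the
transversal disc of radius $\de$, and put
$$
V(p,\de,T)=\phi^{[-T,T]}D(p,\de).
$$
Let $T_0=c_0/\ka$, where $c_0=c_0(n)<1/400$ is so small that lengths in $\xi$
change by a factor at most $1.01$ in time $100T_0$. A {\bf height function} is
a continuous function $T:\Sigma_0\to[1,T_0]$ which is constant outside
$\Nn(r_0)$, and inside is a function of $|w|$ with
$|d\log T/d\log|w||\le1$.

The next lemma is an elementary form of the long thin covers of~\cite{BLR}. The
point is that $m$ and $c$ do not depend on $\ka$ or $T$.

\begin{lemma}\label{le:towers}
There are $m$ and $c$, depending only on $n$, with the following property. Let
$T$ be a height function, let $r$ be sufficiently small, and let
$\de\le c\ka r$. Then there are finitely many points $p_a\notin\Nn(r)$ and
times $t_a\in[4T_a,5T_a]$, where $T_a=T(p_a)$, such that:
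\begin{description}
\item[(i)] The tubes $V(p_a,10\de,10T_a)$ are embedded flow boxes which avoid
$\Nn(r/2)$, and each meets fewer than $m$ others. The tubes
$V(p_a,0.9\de,3T_a)$ cover $\Sigma_0-\Nn(r)$.
\item[(ii)] The {\bf towers} $\phi^{[0,cT_a]}D_a$ over the discs
$D_a=D(\phi^{t_a}p_a,5\de)$ are disjoint.
\item[(iii)] The orbit of each $p\notin\Nn(r)$ meets the {\bf central part}
$D(\phi^{t_a}p_a,\de)$ of some $D_a$ at a positive time less than $9T(p)$.
\end{description}
\end{lemma}

\begin{proof}
The tubes $V(p,25\de,25T_0)$ with $p\notin\Nn(r)$ are embedded. Near a short
orbit this holds because each return $\varsigma^je^{j\ka PY}$ moves $w$ by at
least $\ka|w|/2$. Elsewhere it follows by compactness from the absence of orbits
of period at most $1/\ka$. Since $\de$ is small, the holonomy between the discs
in such a tube changes distances by a factor at most $1.02$, and $T$ varies in
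the tube by a factor at most $1.02$.

Take a maximal family of disjoint tubes $V(p_a,\de/3,T_a)$ with
$p_a\notin\Nn(r)$. Maximality gives the covering property, and hence (iii). If
two of the large tubes in (i) meet, then each lies in the other's enlargement
$V(p_a,25\de,25T_a)$. Comparing volumes gives the bound $m$. Finally, choose
the $t_a$ one at a time. Fewer than $m$ earlier towers can meet the next one,
and each excludes an interval of values of $t_a$ of length at most $4cT_a$. So
there is room if $c\le1/(10m)$.
\end{proof}

Let $\Gg=\SO(2)\times\U(\nu-28)\subset\U(\nu)$, where $\SO(2)$ acts on the
first factor of $\C^{28}=\R^2\otimes\C^{14}$. Note that $\varsigma\in\Gg$.

\begin{lemma}\label{le:frames}
There is a continuous reduction of the unitary frame bundle of $\xi$ to $\Gg$,
which contains the coordinate frames near the short orbits, such that for
$|t|\le T_0$ the matrix of $\Phi^t$ in its frames is within $C\ka|t|$ of $\Gg$.
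\end{lemma}

\begin{proof}
Dropping the symmetric part of the generator of $\Phi^t$ defines a unitary
parallel transport along orbits. By Proposition~\ref{prop:base}(i), it suffices
to find a section of the associated bundle with fiber $F=\U(\nu)/\Gg$ which has
speed at most $C\ka$ along orbits and is the coordinate section near the short
orbits. The coordinate section is parallel.

Since $M_{29}$ divides $n$, the bundle $\xi$ has $28$ sections which are
independent over $\C$. They give a section of the $F$-bundle. As $F$ is simply
connected, we can deform it to be the coordinate section near the short orbits.
Apply Lemma~\ref{le:towers} with $T=T_0$ and $r$ very small. Choose a smooth
function $k\ge0$, supported in $\Nn(2r)$ and the interiors of the towers, which
is at least $1$ on $\Nn(r)$ and has integral at least $1$ along each orbit
through the central part of a tower. Then
$$
u(p)=\int_0^\infty\exp\Big(-\int_0^tk(\phi^sp)\,ds\Big)\,dt
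$$
is continuous, is at most $C/\ka$, and satisfies $Xu=ku-1$. Replace the value
of the section at $p$ by the parallel transport of its value at
$\phi^{u(p)}p$. The new section is parallel where $k=0$, and on $\Nn(3r)$ it is
unchanged. So it is parallel outside compact subsets of the interiors of the
towers.

On a tower, the section is a family of paths $[0,1]\to F$, parametrized by
$D_a$, which are constant over $\partial D_a$. We claim that it can be replaced
by a family with the same boundary values and with speeds at most $C$. Since
the tower has height $cT_0$, this will finish the proof. (A similar device is
used in~\cite{Bo}.)

A normal homogeneous metric on the compact simply connected space $F$ has
positive Ricci curvature~\cite{Be}, so geodesics of energy at least some
$E_0(n)$ have index greater than $2\nu$. By Morse theory~\cite{Mi}, for
$E\ge E_0$ the space of paths between two given points is $2\nu$-connected
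relative to the subspace of paths of energy less than $E$. Triangulate $D_a$ so
finely that the endpoints are almost constant on each simplex. Working one
skeleton at a time, we can deform the family to have energy less than $E_0+j$
on the $j$-skeleton. Replacing these paths by broken geodesics bounds the
speed.
\end{proof}

\section{Profiles and cones}

This section takes place in Euclidean space and is independent of \S2, apart
from the notation $\psi$ and $\Gg$.

\subsection{Registers}

Put $\beta=1/30$, and fix a constant $c_1$ and a positive function $\Omega$ on
$(0,1]$. A {\bf profile} is a function $F:\R^4\to\R$ such that
$$
|F(x)-F(x')|\le c_1|x-x'|^\beta,
$$
and whose oscillation on every ball of radius $\rho\le1$ is at least
$\Omega(\rho)$. We assume that $\cos x_1$ is a profile. Profiles need not be
smooth or bounded. {\it All constants in this section are independent of the
choice of profiles.}

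A {\bf register} is a copy of $\C^{28}$, with positions
$$
Z=(z_\alpha,y_\alpha)_{\alpha\in\{0,1\}^2}\in(\R^2)^8,\qquad x\in\R^4,\qquad
\ga=(\ga^1,\ga^2)\in\R^4\times\R^4
$$
and conjugate momenta $Z^*,x^*,\ga^*$, together with three profiles $A(x)$,
$B_1(\ga^1)$, $B_2(\ga^2)$. We write $B=(B_1,B_2)$. The group $\SO(2)$ rotates
each consecutive pair of positions, and likewise the momenta.

For a polynomial $f(b)=\sum f_\alpha b^\alpha$ which has degree at most one in
each of $b_1,b_2$, let $z(f)=\sum f_\alpha z_\alpha$ and
$y(f)=\sum f_\alpha y_\alpha$. Given values $A,B$, define the linear map
$U=U_{A,B}$ by
$$
UZ=\Big((z-Ay)\big((b-B)^\alpha\big),\ y\big((b-B)^\alpha\big)\Big)_\alpha .
$$
Let it act on $Z^*$ by the inverse transpose, and trivially on the other
coordinates. Then $U$ is symplectic and commutes with $\SO(2)$, and
$$
U_{A,B}U_{A',B'}=U_{A+A',B+B'},\qquad |U^{\pm1}|\le C(1+|A|+|B|)^3 .
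$$

For a tangent vector $v$, we use the values of the profiles at its base point.
The {\bf adapted norm} of $v$ is $\|v\|=|Uv|$. The $z_0$-component $\si$ of $Uv$
is the {\bf signal} of $v$, the $y_0$-component $\up$ is its {\bf slope}, and the
remaining $Z$-components form its {\bf defect} $\Delta$. Thus
$\si=dz_0-A\,dy_0$ and $\up=dy_0$. If $v_Z$ is kept fixed and $A,B$ change by
$A',B'$, with $|A'|,|B'|\le1$, then
\begin{equation}\label{eq:change}
\si_{\rm new}=\si-A'\up,\qquad \up_{\rm new}=\up,\qquad
|\Delta_{\rm new}|\le C_*\big(|\Delta|+|B'|(|\si|+|\up|)\big),
\end{equation}
where $C_*$ is an absolute constant.

A smooth function on a product of registers is {\bf tame} if its derivatives
of each order, including order zero, are bounded in the adapted norms. The flow
of a tame function moves $x$ and $\ga$ at bounded speed. So in bounded time it
changes the adapted norm by a bounded factor, and its derivative is bounded in
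these norms.

\subsection{Transfers}

Consider two registers, a source and a target, and mark everything in the
target with a tilde. For a tangent vector $v$ to their product, $\si,\up,\Delta$
refer to the source, and $v'$ is $v$ with its $Z^*$-component deleted. The next
lemma copies the signal into the target with an arbitrarily large gain.

\begin{lemma}\label{le:transfer}
There is an absolute constant $G$ with the following property. Given an integer
$I$ and a small $\theta>0$, there are positive numbers $d_0=1,d_1,\dots,d_I$ and
$e_1,\dots,e_{I+1}=1$, with $d_{i-1}\le\theta d_i$ and $e_i\le\theta e_{i+1}$,
for which the following holds. For each {\bf index} $1\le i\le I$, each
$\eps>0$ and each {\bf gain} $\Gamma\ge1$, there is a family of maps
$\Psi=\Psi^s$, $0\le s\le2$, called a {\bf transfer}. It is a composite of flows
of tame functions, run for times which are smooth in $s$ and vanish at $s=0$.
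Writing $[v]=\Gamma\|v_Z\|+\|v'\|$, we have:
\begin{description}
\item[(i)] $\Psi$ fixes $Z$, $x$ and $\tilde\ga$. It changes $\tilde A$ by at
most $\theta/d_{i-1}$, and $B$ by at most $\theta e_{i+1}/d_I$.
\item[(ii)] $\|(\Psi_*v)'\|\le C[v]$ and
$\|(\Psi_*v)_{Z^*}-v_{Z^*}\|\le C\Gamma[v]$, where $C$ may depend on $i$ and
$\eps$ but not on $\Gamma$.
\item[(iii)] If $|\up|\le d_I|\si|$ and $|\Delta|\le e_i|\si|$, then
$$
\big\|(\Psi_*v)_{\tilde Z}-v_{\tilde Z}-\psi(s-1)\,\Gamma\,\hat v\big\|\le\eps[v]
$$
for some vector $\hat v$ in the $\tilde Z$-space. At the image point, $\hat v$ has
zero defect, slope at most $\theta d_i|\si|$, and signal within $\theta|\si|$ of
$g\si$, where $g$ is a diagonal matrix with entries in $[1,G]$.
\end{description}
\end{lemma}

The idea is to move the target around a loop on which its signal is positive,
at a phase which depends on $Z$. This requires translations of $\tilde Z$. Their
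Hamiltonians are linear in $\tilde Z^*$, and so are unbounded. We replace the
linear functions by sawtooth functions, which are wrong on their return
strokes. A preliminary shift of $\ga$ ensures that the phase is almost
stationary along $v$ during these strokes.

\begin{proof}
It suffices to treat $\Gamma=1$, with Hamiltonians which do not depend on $Z^*$.
Then (ii) follows from tameness, and the general case follows on conjugating by
$(Z,Z^*)\mapsto(\Gamma Z,Z^*/\Gamma)$. Our Hamiltonians will also be independent
of $x^*$, $\tilde Z$ and $\tilde\ga^*$. So $Z$, $x$, $\tilde Z^*$ and $\tilde\ga$
never move.

\step{Step 1: Cut-offs and tours.} For $j\in\Z^d$, let $\chi_j$ and $\hat\chi_j$ be
translates of two fixed functions $\R^d\to[0,1]$. In the maximum norm, $\chi_j$
is $1$ within distance $1$ of $j$ and $0$ beyond distance $2$, while $\hat\chi_j$
is $1$ within distance $3$ and $0$ beyond distance $4$. The {\it color} of $j$
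is its class mod $9$, so that functions of the same color have disjoint
supports. We apply these functions to two sets of variables:
$$
\mbox{outer: }\ (\tilde x,\ \ga^*,\ \tilde\ga/\de),\qquad
\mbox{inner: }\ (x/\de,\ \ga/\de,\ \tilde x^*/\de^2).
$$
Here $\de$ is small, and $o(1)$ will refer to $\de\to0$. We write $j$ for outer
lattice points and $k$ for inner ones. As subscripts, they denote the value of a
variable or a profile at that lattice point.

Let $\theta'$ be small compared with $\theta/G$. For $0<\rho\le1$, fix a smooth
loop $\tau_\rho:\R/\Z\to\R^4$ in the ball of radius $\rho$, which is constant on
finitely many disjoint intervals, called {\it stops}. We require each point of
the ball to be at a distance $d$ from some stop with
$c_1d^\beta\le\theta'\Omega(\rho)$. Given a profile $F$ and a point $x_0$, let
$F^+$ and $F^-$ be the largest and smallest values of $F(x_0+\tau_\rho)$ on the
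stops. Then $F^+-F^-\ge\Omega(\rho)/2$, and for all $t$
\begin{equation}\label{eq:tour}
-2\theta'\le\frac{F(x_0+\tau_\rho(t))-F^-}{F^+-F^-}\le1+2\theta' .
\end{equation}

\step{Step 2: The flows.} The transfer has one {\it round} for each outer color
and each $r\in\{1,2\}$. A round begins with a {\it shift}. Then, for each inner
color, it has four {\it pushes}, each followed by a {\it sweep}. Let $G$ be twice
the total number of pushes. Each shift has its own parameters $\rho',N'$, and
each push with its sweep has its own parameters $\rho,N$. In the sums below,
$j$ and $k$ run over the current colors.

Let $E_1,E_2$ be the vectors of the $\tilde Z$-space which
$U_{\tilde A_j,\tilde B_j}$ takes to the $r$th unit vectors of the $z_0$-plane and
the $y_0$-plane. Put $\pi_l=\tilde Z^*\cdot E_l/N'$ for $l=1,2$. The shift is
generated by
$$
-\sum_j\hat\chi_j\,(\ga^*-\ga^*_j)\cdot\big(\tau_{\rho'}(\pi_1),\tau_{\rho'}(\pi_2)\big).
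$$

Next, consider the two extreme values of $B_l(\ga_k^l+\tau_{\rho'})$ on the stops.
Let $f_l$ be an affine function which is $0$ at one of them and $1$ at the other.
There are four products $f=f_1(b_1)f_2(b_2)$, one for each of the four pushes,
and their sum is $1$. Choose a stop on which $f_l$ vanishes, and let $S_l$ be a
smooth function on $\R/\Z$ with $S_l'=1$ outside this stop. Define the phase
$$
t=N\,(z-A_ky)(f)_r ,
$$
which is a linear function of $Z$.

We also need smooth functions $\zeta(\tilde x,t)$ and $\eta(\tilde x,t)$, of period
$1$ in $t$, such that on the support of $\chi_j$
\begin{equation}\label{eq:loop}
|\zeta_t|,|\eta_t|\le C(\rho),\qquad
\zeta_t-\big(\tilde A(\tilde x+\tau_\rho(t))-\tilde A_j\big)\eta_t=1+o(1).
\end{equation}
To find them near a point $\tilde x_0$, let $A^\pm$ be the extreme values of
$\tilde A(\tilde x_0+\tau_\rho)$ on the stops. Let $\varphi^\pm$ be bump functions of
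integral $1$ on stops where these values are taken, and put
$$
\eta_t=\frac{\varphi^--\varphi^+}{A^+-A^-},\qquad
\zeta_t=1+\frac{(A^--\tilde A_j)\varphi^--(A^+-\tilde A_j)\varphi^+}{A^+-A^-}.
$$
Both expressions have mean zero, and (\ref{eq:loop}) holds within $O(\de)$ of
$\tilde x_0$. Now patch their primitives by a partition of unity of mesh $\de$
in $\tilde x$.

The push and the sweep are generated respectively by
$$
\frac{N'}N\sum_{j,k}\chi_j\chi_k\big(\zeta\,S_1(\pi_1)+\eta\,S_2(\pi_2)\big)
\qquad\mbox{and}\qquad
\sum_k\hat\chi_k\,(\tilde x^*-\tilde x^*_k)\cdot\tau_\rho(t).
$$
Shifts and sweeps run for time $\psi(s)$, and pushes for time $\psi(s-1)$. All
these functions are tame, because on the support of each term the frozen values
of the profiles are within a bounded distance of the actual ones.

The Hamiltonian of a shift or a sweep depends only on variables which Poisson
commute, so its flow is a shear. A shift moves $\ga$ by $O(\rho')$ and moves no
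outer variable. A sweep moves $\tilde x$ by $O(\rho)$ and $\ga^*$ by $O(\de)$, and
moves no inner variable. A push moves the inner and outer variables by amounts
which tend to $0$ as $N\to\infty$. So we can arrange that the outer variables
move by less than $1/4$ in all, and that the inner ones move by less than $1/4$
between the end of a shift and the end of its round.

\step{Step 3: The effect on $v_{\tilde Z}$.} A sweep does not change $v_{\tilde Z}$,
and a shift changes it by $O(\|v'\|/N')$. Here $v$ is the image of the original
vector under the preceding flows. Suppose now that $s\ge1$, so that shifts and
sweeps run for time $1$. As a function of $NZ$ and the other variables, the
Hamiltonian of a push is $1/N$ times a tame function which is independent of
$N$. Expanding its flow to first order, we see that up to an error
$O(\|v'\|/N)$ it adds to $v_{\tilde Z}$ the product of $\psi(s-1)$ with
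\begin{equation}\label{eq:push}
\chi_j\chi_k\;(z-A_ky)(f)_r(v)\;\big(\zeta_tS_1'E_1+\eta_tS_2'E_2\big).
\end{equation}

Let $B$ and $\Delta$ have the values which they had at the beginning of the
round. If $\chi_j\chi_k\ne0$, then the shift took place where $\hat\chi_j=1$, and so
it subtracted $\tau_{\rho'}(\pi_l)$ from $\ga^l$. Hence
$$
B_l=B_l\big(\ga_k^l+\tau_{\rho'}(\pi_l)\big)+o(1).
$$
By (\ref{eq:tour}) and the choice of $S_l$, this gives
$$
-5\theta'\le f(B)\le2,\qquad f(B)\,(S_l'(\pi_l)-1)=o(1).
$$
Expanding $f$ about $B$ shows that $(z-A_ky)(f)(v)$ differs from $f(B)\si$ by at
most $C(\rho')|\Delta|+o(1)|\si|$. So (\ref{eq:push}) equals
\begin{equation}\label{eq:main}
\chi_j\chi_k\,f(B)\,\si_r\,(\zeta_tE_1+\eta_tE_2),
\end{equation}
plus a combination of $E_1$ and $E_2$ whose adapted norm is at most
\begin{equation}\label{eq:rem}
C(\rho,\rho')|\Delta|+o(1)|\si| .
\end{equation}
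The sweep which follows adds $\tau_\rho(t)$ to $\tilde x$. By (\ref{eq:loop}), the
signal of $\zeta_tE_1+\eta_tE_2$ is then $1+o(1)$ times the $r$th unit vector. Its
slope is at most $C(\rho)$, and the defects of $E_1,E_2$ are $o(1)$ at all times.

For each $r$, there is a round in which one of the $\chi_j$ equals $1$
throughout. In that round there is an inner color for which one of the $\chi_k$
equals $1$ during all four pushes. These four pushes contribute $1$ to the sum
of the coefficients $\chi_j\chi_kf(B)$. Hence, for each $r$, the whole sum lies
between $1-3G\theta'$ and $G$.

\step{Step 4: Choice of the parameters.} First take $i=1,\dots,I$ in increasing
order, and choose the radii $\rho$ in the order in which the sweeps occur. Take
them so small that the sweeps of transfer $i$ change $\tilde A$ by less than
$\theta/(2d_{i-1})$ in all. Take them also to decrease so quickly that, by
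(\ref{eq:change}), later sweeps change the signal of (\ref{eq:main}) by less than
$\theta'|\si|$. Then choose $d_i\ge d_{i-1}/\theta$ so that $\theta d_i$ exceeds
$2G(1+C(\rho))$ for all these radii.

Next take $i=I,\dots,1$ in decreasing order, and choose the radii $\rho'$ from
the last round to the first. Take them so small that $B$ changes by less than
$\theta e_{i+1}/(2d_I)$ in all. Once the radius of a round is known, we need
$C(\rho,\rho')|\Delta|\le\theta'|\si|$ at the beginning of that round. By
(\ref{eq:change}), this holds if the radii of the earlier rounds and the number
$e_i$ are small enough. These are chosen afterwards, with $e_i$ last.

Given $\eps$, now choose $\de$. Finally choose the numbers $N'$ and $N$ in the
order in which they occur. The size of $\|v'\|$ before any one flow is bounded in
terms of earlier choices, so the errors $O(\|v'\|/N')$ and $O(\|v'\|/N)$ can be
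made as small as we like relative to the original $[v]$. Let $\hat v$ be the sum
of the vectors (\ref{eq:push}) with its defect, which is $o(1)|\si|$, set to
zero. Then (iii) holds for $s\ge1$. For $s\le1$ there are no pushes and the
coefficient of $\hat v$ is zero, so (iii) holds in this case too.
\end{proof}

\subsection{Contracting the cones}

Write $\C^\nu$ as the product of three registers, numbered $0,1,2$, and a factor
which will not move. In registers $1$ and $2$ all the profiles are $\cos x_1$,
so that their adapted norms are equivalent to the Euclidean one. The profiles of
register $0$ are arbitrary. From now on $U$, $\si$, $\up$, $\Delta$ and
$\|v\|=|Uv|$ refer to register $0$, unless we say otherwise. We use cones
\begin{equation}\label{eq:cones}
\{v:\ |\up|\le d|\si|,\quad|\Delta|\le e|\si|,\quad\|v\|\le\Lambda|\si|\},\qquad\Lambda>1.
\end{equation}
In the coordinates $Uv$ such a cone is constant and $\Gg$-invariant. It contains
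the $z_0$-plane and meets $\{\si=0\}$ only in $0$.

\begin{prop}\label{prop:kick}
For each integer $L$ there are cones $\Cc_0\subset\dots\subset\Cc_{L+3}$ of the
form {\rm(\ref{eq:cones})}, with strictly increasing $d,e,\Lambda$, and finitely
many smooth functions $t_j(\la,s)$ on $[0,L]\times[0,1]$, vanishing at $s=0$,
with the following property. For any profiles there are tame functions $H_j$
such that the composite $g_{\la,s}$ of their flows, run for times
$t_j(\la,s)$, satisfies
$$
(g_{\la,s})_*\Cc_k\subset\Cc_{k+3},\qquad(g_{\la,1})_*\Cc_k\subset\Cc_0,
\qquad\mbox{where }k=\lfloor\la\rfloor .
$$
\end{prop}

\begin{proof}
Apply Lemma~\ref{le:transfer} with $I=3L+12$, and with $\theta$ sufficiently
small in terms of $G$ and $C_*$. The cone $\Cc_k$ will have
$$
d=d_{3k+2},\qquad e=e_{3k+3},\qquad\Lambda=2^{3\mu_k},
$$
for numbers $\mu_0<\mu_1<\cdots$ to be chosen.

\step{Step 1: Batches.} Choose $\eps_1,\dots,\eps_I$ in turn. Each is so small that
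its product with $d_I$, and with the constants in Lemma~\ref{le:transfer}(ii)
for all the earlier indices, is negligible compared with $\theta e_1$. A transfer
of index $i$ is {\it standard} if $\eps=\eps_i$.

A {\it batch} is a composite of transfers with the same source and target, in
which the transfers with $s\ne0$ have strictly increasing indices. If the
hypothesis of Lemma~\ref{le:transfer}(iii) holds for the first of these, then by
(i) and (\ref{eq:change}) it holds for all. For the same reason, the later
transfers change the signal of each vector $\hat v$ only by a relative amount
$O(\theta^2)$, and they do not change its slope or defect. Up to relative errors
$O(\theta)$, these signals are images of the source signal under positive
diagonal matrices. So they lie in nearly the same quadrant and do not cancel.

Suppose that the batch has at most four transfers with $s\ne0$, that these are
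standard with gains within a factor $16$ of some $\Gamma'$, and that one of them
has $s=2$. Let $\si_S$ be the source signal, and assume that $\|v'\|$ is
sufficiently small compared with $\Gamma'|\si_S|$. It follows that the batch
leaves in the target a signal
$$
\si_T=\Gamma'\big(g\si_S+O(\theta|\si_S|)\big),
$$
where $g$ is diagonal with entries in $[1/16,64G]$. The defect there is at most
$e_1|\si_T|$, and the slope is at most $d_i|\si_T|$, where $i$ is the last index.

\step{Step 2: A complete cycle.} Let $\chi:\R\to[0,1]$ be smooth, supported in
$(-1,1)$ and equal to $1$ on $[-1/2,1/2]$. Let $\bar l\in\{0,1\}$ be the parity of
the integer $l$. Given $\la$ and $\mu\ge\mu_0$, we apply in order the following
three batches of standard transfers. Here $k'$ and $l$ run over the nonnegative
integers.
$$
\begin{array}{c|c|c|c|c}
\mbox{batch}&\mbox{registers}&\mbox{index}&\mbox{gain}&\mbox{parameter }s\\ \hline
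1&0\to1&3k'+3+\bar l&2^{4l}&2\chi(\la-k')\chi(\mu-l)\\
2&1\to2&1+\bar l&2^{3l}&2\chi(\mu-l)\\
3&2\to0&1+\bar l&2^{2l}&2\chi(\mu-l)
\end{array}
$$
Put $\Gamma=2^\mu$ and $k=\lfloor\la\rfloor$, and start with a vector such that
\begin{equation}\label{eq:input}
|\si|=1,\qquad|\up|\le d_{3k+2},\qquad|\Delta|\le e_{3k+3},\qquad\|v\|\le\Gamma^3 .
\end{equation}
If $\mu_0$ is large, Step 1 applies three times, as follows.

After batch 1, the signal in register $1$ has size comparable to $\Gamma^4$. The
$Z^*$-component in register $0$ is $O(\Gamma^8)$, and all other components are
$O(\Gamma^4)$. Batch 2 does not involve register $0$. After it, the signal in
register $2$ has size comparable to $\Gamma^7$. The $Z^*$-component in register
$1$ is $O(\Gamma^{10})$, and all other components are $O(\Gamma^8)$. Batch 3 does
not involve register $1$. After it, the signal in register $0$ has size
comparable to $\Gamma^9$, and all components are $O(\Gamma^{11})$. So the final
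vector satisfies
\begin{equation}\label{eq:output}
|\up|\le d_2|\si|,\qquad|\Delta|\le e_1|\si|,\qquad
\|v\|\le C\Gamma^2|\si|\le2^{3(\mu-1)}|\si|,
\end{equation}
again because $\mu_0$ is large. This fixes $\mu_0$. Put $\mu_1=\mu_0+1$.

\step{Step 3: Turning a cycle on.} We will always have $\mu\le\mu(\la)$, where
$\mu(\cdot)$ is a smooth increasing function with $\mu(k)=\mu_k$. We add a fourth
batch, from register $2$ to register $0$. Its transfer number $k'$ has index
$3k'+3$, gain $2^{2\mu_{k'+1}+2}$, parameter $2\chi(\la-k')$, and a special value
$\eps'_{k'}$ of $\eps$. Multiplying the parameters of the batches by smooth
functions, we pass from the identity to the cycle of Step 2 in four stages:
\begin{description}
\item[(a)] turn on batches 1 and 2;
\item[(b)] turn on batch 4;
\item[(c)] turn on batch 3;
\item[(d)] turn off batch 4.
\end{description}

Transfer $k'$ of batch 4 is used only when $\mu\le\mu_{k'+1}$. Starting from
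(\ref{eq:input}), the quantity $[v]$ for this transfer is therefore bounded in
terms of $\mu_{k'+1}$ and $\eps'_{k'-1}$. Choose $\eps'_{k'}$ so that
$\eps'_{k'}[v]\le\theta e_1$.

We claim that at all stages the image of (\ref{eq:input}) satisfies
\begin{equation}\label{eq:partial}
|\si|\ge1/4,\qquad|\up|\le d_{3k+11}|\si|,\qquad|\Delta|\le e_{3k+12}|\si| .
\end{equation}
In stage (a), the signal and the slope in register $0$ do not change. Batch 1
has indices at most $3k+7$, so by (\ref{eq:change}) the defect stays below
$e_{3k+8}$.

In stage (b), the $Z$-component in register $0$ is the original one, plus
nonnegative multiples of at most two vectors $\hat v$, plus an error
$O(\theta e_1)$. Batch 4 changes $A$ by at most $2\theta/d_{3k+2}$, so the original
signal changes by at most $2\theta$. By Step 1, the signals of the $\hat v$ lie in
nearly the same quadrant as the original signal. These vectors have zero defect
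and come from indices at most $3k+6$. This gives (\ref{eq:partial}).

In stages (c) and (d), batches 3 and 4 together form a batch in which some
transfer has $s=2$ and gain at least $\Gamma^2/4$. The vectors $\hat v$ then give
a signal of size at least comparable to $\Gamma^9$. The original component and
the errors are negligible, as in Step 2, and (\ref{eq:partial}) follows again.

For $\la\le k'$ only the transfers of batch 4 numbered up to $k'$ are used. So
the norm of the image is bounded in terms of $\mu_0,\dots,\mu_{k'+1}$ and
$\eps'_0,\dots,\eps'_{k'}$. Choose $\mu_{k'+2}>\mu_{k'+1}$ so that
$2^{3\mu_{k'+2}}$ exceeds four times this bound. This defines
$\eps'_0,\mu_2,\eps'_1,\mu_3,\dots$ in turn. Since $\la\le k+1$, the image of
(\ref{eq:input}) lies in $\Cc_{k+3}$ at all stages.

\step{Step 4: The maps $g_{\la,s}$.} Fix an integer $J_0\ge\mu_L$. Compose the
cycles with
$$
\mu=\mu_0+(1-j/J_0)(\mu(\la)-\mu_0),\qquad j=0,\dots,J_0,
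$$
and turn them on one after another, in this order, as $s$ goes from $0$ to $1$.
Up to scaling, a vector of $\Cc_k$ satisfies (\ref{eq:input}) for the first
cycle. By (\ref{eq:output}), the output of a complete cycle satisfies
(\ref{eq:input}) for the next one, and the output of the last lies in $\Cc_0$.
For $s<1$ we apply Step 3 to the cycle which is being turned on.
\end{proof}

\section{Proof of the main results}

We regard the first $28$ coordinates of $\C^\nu$ as register $0$, and choose the
rates of $Y$ as follows:
$$
\begin{array}{c|ccccc}
\mbox{position}&z_\alpha&y_\alpha&x&\ga&\mbox{all others}\\ \hline
\mbox{rate}&2-\beta|\alpha|&2-\beta|\alpha|-\beta&1&-1&1
\end{array}
$$
The data $c_1,\Omega,L$ of \S3 will depend only on $n$, and hence so will the
cones and the tame bounds in Proposition~\ref{prop:kick}. After these are fixed,
we take a large number $K$, put
$$
\ka=K^{-14},
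$$
and take $\Sigma_0$ from Proposition~\ref{prop:base}, with the frames of
Lemma~\ref{le:frames}. Last of all we choose a very small length $\ell$.
Constants $C$ depend only on $n$, as do the implied constants in bounds by
powers of $K$. The constants in terms $O(\ell)$ and $O(\ell^2)$ may depend on $K$
and $\Sigma_0$.

\subsection{The cone fields}

Fix a large even integer $Q$. In polar coordinates $(R,\vartheta)$ on $\R^2$, put
$R_j=R/Q^j$ and
$$
W=\sum_{j\ge1}\psi(2-R_j/K^{30})\,R_j^{\,\beta}\cos(Q^j\vartheta).
$$

\begin{lemma}\label{le:W}
The function $W$ is even, and is homogeneous of degree $\beta$ for $R\le K^{30}$.
It satisfies $|W|+|R\,\partial_RW|\le CK$ and $|W(x)-W(x')|\le C|x-x'|^\beta$.
Its oscillation on each disc of radius $\rho\le1$ is at least $\rho^\beta/C$.
\end{lemma}

\begin{proof}
The $j$th term is at most $R_j^\beta$, has gradient $O(R_j^{\beta-1})$, and
vanishes if $R_j\ge2K^{30}$. All but the last statement follow by summing
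geometric series. A disc of radius $\rho$ contains a point with $R\ge\rho/2$
within $\rho/2$ of its center. Take the least $j\ge1$ with $R_j\le\rho/100$, so
that $R_j\ge\rho/(100Q)$. On a circular arc of length $2\pi R_j$ through this
point, the $j$th term has oscillation $2R_j^\beta$. The other terms together have
oscillation $O(Q^{-\beta}+Q^{\beta-1})R_j^\beta$, which is less than $R_j^\beta$ if
$Q$ is large.
\end{proof}

We now define three functions $A,B_1,B_2$ on $\Sigma_0$. Fix a small $r_1$,
independent of $\ell$, such that on $\Nn(3r_1)$ the frames and the discs are given
by the coordinates. Let $\chi_0=\psi(2-|w|/r_1)$. Apply
Lemma~\ref{le:towers}(i) with $r=r_1$, $\de=K^5\ell$ and $T=K^8$, and assign
numbers $k_a\in\{1,\dots,m\}$ to the tubes so that tubes which meet have
different numbers. Let $\chi_a$ be a product cut-off function which is $1$ on
$V(p_a,\de,3T)$ and is supported in $V(p_a,2\de,4T)$. A frame at $p_a$ gives
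coordinates on $D(p_a,10\de)$. Let $x_3^a$ be the coordinate $x_3$, extended to
the tube so as to be constant along orbits. Put
$$
A=\chi_0\,W(x_1/\ell,x_2/\ell)+\sum_a\chi_a\cos(k_ax_3^a/\ell).
$$
The first term is well defined because $W$ is even. Define $B_1$ and $B_2$ in the
same way, with $\ga^1$ and $\ga^2$ in place of $x$. These functions are $O(K)$,
and they change at rate $O(K^{-8})$ along orbits.

On a disc $D(p,5K^4\ell)$, let $u\in\C^\nu$ denote the coordinates given by a
frame at $p$, divided by $\ell$.

\begin{lemma}\label{le:freeze}
There are $c_1$ and $\Omega$, depending only on $n$, such that on each of these
discs $A,B_1,B_2$ are within $C/K$ of profiles in the variables $x,\ga^1,\ga^2$ of
$u$.
\end{lemma}

\begin{proof}
On the disc, the cut-off functions are constant up to $O(1/K)$. The function
$x_3^a/\ell$ is affine in $u$ up to $O(\ell)$. By Lemma~\ref{le:frames}, its linear
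part is within $O(\ka K^8)$ of a unit linear form in $(x_3,x_4)$. Since
$\ka K^8K^4=K^{-2}$, the function $A$ is within $C/K$ of
$$
a_0W(x_1+x_1^0,\,x_2+x_2^0)+\sum_{k=1}^ma_k\cos\big(k\,l_k(x_3,x_4)+\varphi_k\big).
$$
Here the $l_k$ are unit linear forms, and the constants $a_k$ lie in $[0,1]$, one
of them being $1$. These functions satisfy a uniform H\"older bound. If $a_0=1$,
the lower bound on the oscillation comes from Lemma~\ref{le:W}. Otherwise it
comes from the trigonometric sum, which belongs to a compact,
translation-invariant family of nonconstant analytic functions. The same
argument applies to $B_1$ and $B_2$.
\end{proof}

The frames and the functions $A,B_1,B_2$ turn the cones $\Cc_k$ into cone fields
in $\xi$, which we denote by the same letters.

\begin{lemma}\label{le:transport}
If $K$ is large, then:
\begin{description}
\item[(i)] $\Phi^t\Cc_k\subset\Cc_{k+1}$ for $0\le t\le10K^7$.
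\item[(ii)] Along an orbit segment in $\Nn(K^{30}\ell)$ we have
$\Phi^t\Cc_k\subset\Cc_k$. There is $C_1=C_1(n)$ such that
$\Phi^t\Cc_{L+3}\subset\Cc_0$ if its duration $t$ is at least $C_1/\ka$.
\end{description}
\end{lemma}

\begin{proof}
(i) In the frames, $\Phi^t$ is within $O(\ka K^7)$ of $\Gg$. The maps $U^{\pm1}$
have norm $O(K^3)$ and commute with $\Gg$, and $A,B$ change by $O(1/K)$. So in
the coordinates $Uv$, the map $\Phi^t$ is within $O(1/K)$ of $\Gg$.

(ii) Here $\Phi^t=e^{\ka tY}$. By homogeneity, $A$ is multiplied by
$e^{\beta\ka t}$ and $B$ by $e^{-\beta\ka t}$. The rates were chosen so that
$\Phi^t$ is then equal to $e^{\ka tY}$ in the coordinates $Uv$ as well. The signal
grows at rate $2\ka$, and every other component at a rate at most
$(2-\beta)\ka$.
\end{proof}

\subsection{The perturbation}

Apply Lemma~\ref{le:towers} again, this time with
$$
r=K^{19}\ell,\qquad\de=K^4\ell,\qquad T=\max\big(K^7,\ T_0\min(1,r/|w|)\big),
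$$
where $T=K^7$ away from the short orbits. Thus $T=T_0$ on $\Nn(r)$ and $T=K^7$
outside $\Nn(K^{26}\ell)$. From now on, $D_a$ and the towers refer to this
application of the lemma. On $D_a$ put $\varrho=|u|/K^4$, so that the central
part is $\{\varrho\le1\}$. A {\it hit} is an intersection of an orbit with one of
the $D_a$.

\begin{lemma}\label{le:hits}
An orbit segment with no central hit has at most $L_0=L_0(n)$ hits, and spends
time at most $C/\ka$ outside $\Nn(r/8)$.
\end{lemma}

\begin{proof}
After its first point $p$ outside $\Nn(r)$, the segment lasts at most $9T(p)$.
In this time it meets disjoint towers of height comparable to $T(p)$. Before
that point it follows the linear flow, which spends time at most $C/\ka$ in
$\Nn(r)-\Nn(r/8)$. The towers met there have height comparable to $1/\ka$, and
there are none in $\Nn(r/2)$.
\end{proof}

We take $L=10L_0+20$ in Proposition~\ref{prop:kick}. The parameter $\la$ must
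increase whenever an orbit passes through a tower without having its cone
contracted. To arrange this, we define a counter $\mathfrak c$ along the orbits
of $\phi$. It changes in two ways.

At a hit, $\mathfrak c$ is replaced by
$$
\psi(2\varrho-2)\,\big(\mathfrak c+\psi(8-2\varrho)\big).
$$
So it is reset to $0$ if $\varrho\le1$, it increases by $1$ if
$3/2\le\varrho\le7/2$, it does not decrease if $\varrho\ge3/2$, and it is unchanged
if $\varrho\ge4$.

On a passage through $\Nn(r/4)$, the counter is multiplied by
$$
\psi\Big(2-\frac\ka{C_1}\int\psi(2-8|w|/r)\,dt\Big).
$$
So it is unchanged if the passage lasts less than $C_1/\ka$, and it is reset to
$0$ if the orbit spends time $2C_1/\ka$ in $\Nn(r/8)$.

By Lemma~\ref{le:hits}, the value of $\mathfrak c$ on arrival at a point of $D_a$
is determined by the preceding orbit segment of duration $C/\ka$, and lies in
$[0,L_0]$. It is a smooth function of $u$. Indeed, it is a polynomial in a
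bounded number of the cut-off functions above, composed with holonomies over
times at most $C/\ka$. In the coordinates $u$, these holonomies are within
$O(\ell)$ in $C^2$ of affine maps, and the linear parts have norm at most $C$ by
Proposition~\ref{prop:base}(i). Hence the functions
$$
\la(u)=10+10\,\mathfrak c,\qquad s(u)=\psi(3-\varrho)
$$
on $D_a$ have derivatives of order $j=1,2$ bounded by $CK^{-4j}$.

For each disc $D_a$, take the profiles given by Lemma~\ref{le:freeze} and the
corresponding functions $H_j$ of Proposition~\ref{prop:kick}. Let $\varphi_j$ be
bump functions of integral $1$ with consecutive disjoint supports in $(0,1)$.
Put
$$
F_a(t,u)=\sum_j\varphi_j(t)\;t_j\big(\la(u),s(u)\big)\,H_j(u).
$$
On the tower over $D_a$, with flow box coordinates $(t,u)$, define
$$
h=\frac{\ell^2}{cT_a}\,F_a\Big(\frac t{cT_a},u\Big).
$$
Extend $h$ by zero to $\Sigma_0$, and then to a neighbourhood so as to be constant
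along normals. Let $H_0$ be a function which vanishes on $\Sigma_0$ and has
Hamiltonian vector field $X$ there. The hypersurface of
Theorem~\ref{thm:main} is
$$
\Sigma=\{H_0+h=0\}.
$$

\begin{lemma}\label{le:convex}
If $K$ is large and $\ell$ is then taken small, the principal curvatures of
$\Sigma$ lie in $[1/20,3]$.
\end{lemma}

\begin{proof}
We have $h=O(\ell^2)$ and $dh=O(\ell)$. Since the $H_j$ are tame and
$|U|=O(K^3)$, the Hessian of $F_a$ in $u$ is $O(K^6)$. The functions $\ell u$ have
first derivatives at most $C$ on the tower, and the derivatives of $t$ and
$\ell u$ of order at most two are bounded independently of $\ell$. Hence
$$
|h''|\le CK^6/T_a+O(\ell)\le C/K+O(\ell),
$$
and the lemma follows from Proposition~\ref{prop:base}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Outside the towers, $\Sigma$ coincides with $\Sigma_0$. Identify the top of each
tower with its base by the unperturbed flow. Then a characteristic of $\Sigma$
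can be described as an orbit of $\phi$ which, at each hit with $\varrho\le3$,
{\it jumps} to another point of the same disc and continues from there. We call
the jump {\it complete} if $\varrho\le2$, in which case $s=1$.

In the coordinates $(t/cT_a,u)$, the equation of the characteristics is
$\dot u=J\nabla F_a$ up to a term which is $O(\ell)$ in $C^1$. Fix the starting
point of a jump, and use the linear coordinates given by the value of $U$ there.
On balls of bounded radius in these coordinates, the $H_j$ have bounded
derivatives, while the first two derivatives of $\la$ and $s$ are $O(1/K)$. Thus
the jump is within $O(1/K)$ in $C^1$ of the map $g_{\la,s}$, with $\la$ and $s$
frozen at the starting point. In particular it moves $u$ by $O(K^3)$, and so it
changes the functions $\varrho$ and $\la$ by $O(1/K)$.

The true values of $A,B$ differ from the profiles by $O(1/K)$. For large $K$, all
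these errors are absorbed by passing to the next larger cone once before the
jump and once after it. So Proposition~\ref{prop:kick} gives:
\begin{quote}
$(*)$\quad a jump takes $\Cc_{\lfloor\la\rfloor-1}$ into
$\Cc_{\lfloor\la\rfloor+4}$, and into $\Cc_1$ if it is complete.
\end{quote}
Between two consecutive jumps there is no central hit. So such a segment lasts
at most $9K^7$ after its first point outside $\Nn(K^{30}\ell)$. By
Lemma~\ref{le:transport}, it takes $\Cc_k$ into $\Cc_{k+1}$, and so does any part
of it.

Now cut each orbit just after every complete jump. During each passage through
$\Nn(r/4)$, cut it also whenever a further time $C_1/\ka$ has elapsed. Follow a
vector which lies in $\Cc_2$ at one cut, as far as the next cut. We claim that it
lies in $\Cc_{\lfloor\la\rfloor-1}$ on arrival at each jump.

At the first jump it lies in $\Cc_3$, and $\la\ge10$. Suppose that the claim holds
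at some jump, and that no cut occurs before the next one. Then this jump is not
complete, so it lands where $3/2\le\varrho\le7/2$. All hits before the next jump
have $\varrho>3$, and all passages through $\Nn(r/4)$ last less than $C_1/\ka$. By
the definition of the counter, the value of $\la$ at the next jump is at least
$\la+10-O(1/K)\ge\la+9$. By $(*)$, the vector arrives there in
$\Cc_{\lfloor\la\rfloor+5}$. This proves the claim.

At the next cut the vector lies in $\Cc_1$, either by $(*)$ or by
Lemma~\ref{le:transport}(ii). Since $\la\le L$, the number of jumps between two
cuts is bounded. By Lemma~\ref{le:hits}, so is the time between them. Hence
Lemma~\ref{le:cone} applies with $\Cc=\Cc_1$ and $\Cc'=\Cc_2$, and $\Sigma$ is
partially hyperbolic. It is smooth by construction and strictly convex by
Lemma~\ref{le:convex}.\qed

\subsection{Proof of Theorem~\ref{thm:cons}}

A hypersurface which is $C^2$-close to $\Sigma$ is strictly convex, and its
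linearized flow over a fixed time is close to that of $\Sigma$. Partial
hyperbolicity is expressed by strictly invariant cones, so it persists, with
uniform constants. Let $\Oo$ be such a neighbourhood of $\Sigma$. Along a closed
characteristic, $E^u$ is an invariant $2$-plane which is expanded at a uniform
exponential rate. This proves (i). Also, every orbit has two Lyapunov exponents
bounded below by a positive constant, so (iii) follows from Pesin's entropy
formula~\cite{Pe}.

For (ii), write $\Sigma$ as a level of a smooth function with positive definite
Hessian. One can take the square of its gauge function, smoothed near the
origin. Suppose that $\Sigma$ lies in the ball of radius $R-1$. Approximate this
function by a polynomial, in $C^2$ on the ball of radius $R+1$, and add
$(|p|/R)^{2N}$. For large $N$ the added term is convex, is $C^2$-small near
$\Sigma$, and dominates the Hessian of the polynomial outside the ball of radius
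$R+1$. The sum is the required polynomial.\qed

\section{Positive paths in Hamiltonian systems}

Let $H$ be the Hamiltonian which is homogeneous of degree $2$ and equals $1/2$
on a hypersurface in $\Oo$. Along each nonzero solution $p(t)$, the linearized
system
$$
\dot A_t=JH''(p(t))A_t
$$
defines a positive path in the sense of~\cite{LM}. By Theorem~\ref{thm:main} and
its persistence, all these paths grow at a uniform exponential rate. Thus none
of the periodic linear systems obtained in this way is stable. In Krein's theory
positivity is a source of stability which survives perturbation. The example
shows that it is also compatible with instability of all orbits, in a form
which survives perturbation equally well.

\begin{remark}
(i) The linear theory accounts for two features of the construction. In step
(c) of Proposition~\ref{prop:base}, the eigenvalues leave the circle through one
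of the nilpotent classes at $-1$ studied in~\cite[\S3]{LM}. This fixes the side
on which the multipliers of the doubled orbits appear, and so leaves a definite
amount of convexity for the rest of the proof. Next, some of the short orbits
have only negative multipliers. An unstable line bundle on the sphere would be
orientable, which is why we work with $\dim E^u=2$.

\medskip\noindent
(ii) Some restriction on $n$ is necessary in Theorem~\ref{thm:main}. The plane
bundle $E^u$ over $S^{2n-1}$ is trivial, so together with $X$ it gives three
independent vector fields, and $n$ must be even. The divisibility by $M_{29}$
was used only in Lemma~\ref{le:frames}. We do not know the least dimension in
which a convex hypersurface can be partially hyperbolic.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AW} J.~F. Adams and G. Walker, On complex Stiefel manifolds,
{\it Proc. Cambridge Philos. Soc.} {\bf 61} (1965), 81--103.

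\bibitem{AT} M.~F. Atiyah and J.~A. Todd, On complex Stiefel manifolds,
{\it Proc. Cambridge Philos. Soc.} {\bf 56} (1960), 342--353.

\bibitem{BLR} A. Bartels, W. L\"uck and H. Reich, Equivariant covers for
hyperbolic groups, {\it Geom. Topol.} {\bf 12} (2008).

\bibitem{Be} V.~N. Berestovskii, Homogeneous Riemannian manifolds of positive
Ricci curvature, {\it Math. Notes} {\bf 58} (1995).

\bibitem{BRT} M. Bessa, J. Rocha and M.~J. Torres, Shades of hyperbolicity for
Hamiltonians, arXiv:1212.4874.

\bibitem{Bo} J. Bochi, Cocycles of isometries and denseness of domination,
{\it Q. J. Math.} {\bf 66} (2015).

\bibitem{BG} J. Bochi and N. Gourmelon, Some characterizations of domination,
{\it Math. Z.} {\bf 263} (2009), 221--231; arXiv:0808.3811.

\bibitem{DDE} G. Dell'Antonio, B. D'Onofrio and I. Ekeland, Les syst\`emes
hamiltoniens convexes et pairs ne sont pas ergodiques en g\'en\'eral,
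{\it C. R. Acad. Sci. Paris} {\bf 315} (1992).

\bibitem{E1} I. Ekeland, Une th\'eorie de Morse pour les syst\`emes hamiltoniens
convexes, {\it Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} {\bf 1} (1984).

\bibitem{E2} I. Ekeland, {\it Convexity Methods in Hamiltonian Mechanics},
Springer, 1990.

\bibitem{LM} F. Lalonde and D. McDuff, Positive paths in the linear symplectic
group, arXiv:dg-ga/9606006.

\bibitem{LZ} Y. Long and C. Zhu, Closed characteristics on compact convex
hypersurfaces in $\R^{2n}$, {\it Ann. of Math.} {\bf 155} (2002), 317--368.

\bibitem{Mi} J. Milnor, {\it Morse Theory}, Princeton University Press, 1963.

\bibitem{Na} J. Nash, $C^1$ isometric imbeddings, {\it Ann. of Math.} {\bf 60}
(1954), 383--396.

\bibitem{Pe} Ya.~B. Pesin, Characteristic Lyapunov exponents and smooth ergodic
theory, {\it Russian Math. Surveys} {\bf 32} (1977).

\bibitem{Ro} R.~C. Robinson, Generic properties of conservative systems,
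{\it Amer. J. Math.} {\bf 92} (1970), 562--603.

\bibitem{Sh} T. Shibata, A strictly convex $C^2$ energy hypersurface in $\R^4$
without elliptic Reeb orbits, arXiv:2612.21436.

\bibitem{W} Y. Wang, Hyperbolic periodic orbits and homoclinic dynamics on
contact and Finsler spheres, arXiv:2612.27827.

\end{thebibliography}

\end{document}
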